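\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mm}{\mathcal{M}}

\begin{document}
\title[Large deviations for codegrees]{Large deviations for codegrees and quadratic identities in the Erd\H{o}s-R\'enyi random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How unlikely is it that the codegrees of a dense random graph take prescribed values? Events of this kind have probability $e^{-cn^2}$, but the cut metric does not detect them. This paper finds the sharp exponent for prescribing any fixed proportion of the codegrees of $G(n,p)$ to within $o(\sqrt n)$, and, for $p<1/2$, describes the conditioned graph when the exponent is attained. The proof rests on a regularity theorem for inner products, which says that such quadratic constraints can only be met for linear reasons. As applications, we prove the conjecture of Deneanu and Vu that a random sign matrix is normal with probability $2^{-(1/2+o(1))n^2}$, and we show that there are only $2^{o(n^2)}$ Hadamard matrices and strongly regular graphs of order $n$.
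\end{abstract}
\maketitle

\section{Introduction}
\subsection{Rare events and the cut metric}
Fix $p\in(0,1)$ and let $A$ be the adjacency matrix of $G(n,p)$. Chatterjee and Varadhan \cite{cv} proved that $G(n,p)$ obeys a large deviation principle at speed $n^2$ in the space of graphons with the cut metric $\delta_\Box$ (see \cite{lovasz} for these notions). Their theorem turns the tails of subgraph densities into variational problems. Those problems have been studied in \cite{lz, zhao} and recently in \cite{likny, huangli}, and sparse graphs have been treated in \cite{cd, hms}, among many other papers.

Many natural events of probability $e^{-cn^2}$ lie outside this theory. Consider the event that $G(n,1/2)$ is strongly regular. The Paley graphs converge to the constant graphon $1/2$, where the rate function vanishes, so the large deviation upper bound is trivial. The reason is that the cut metric sees the codegrees $(A^2)_{ij}$ only to precision $o(n)$, whereas they fluctuate on the scale $\sqrt n$. The same difficulty arises when one counts Hadamard matrices, symmetric designs, or normal sign matrices. For Hadamard matrices and normal matrices, the best upper and lower bounds that we know of \cite{dv, fjz} differ by a factor $e^{cn^2}$.

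This paper develops a theory for constraints that are finer than the scale $\sqrt n$. Its main consequences are the following.
\begin{enumerate}[(1)]
\item The largest possible probability that a proportion $\alpha$ of the codegrees lie within $o(\sqrt n)$ of prescribed values is $\max\{p,1-p\}^{(\alpha/2+o(1))n^2}$ (Theorem \ref{main}). For $p<1/2$, the optimal structures are disjoint unions of random graphs and balanced random bipartite graphs (Theorem \ref{conditional}).
\item The number of Hadamard matrices of order $n$ is at most $2^{o(n^2)}$. The same holds for symmetric designs and strongly regular graphs (Corollary \ref{hadamard}).
\item A uniformly random $n\times n$ sign matrix is normal with probability $2^{-(1/2+o(1))n^2}$, as conjectured in \cite{dv} (Corollary \ref{normal}).
\end{enumerate}
All three follow from Theorem \ref{regularity}, which plays the part that Szemer\'edi's lemma plays in \cite{cv}. The paper does not settle the question in \cite{cv} about the optimizers for triangle counts, and it does not give exponents for constraints at precision exactly of order $\sqrt n$.

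Throughout, $\Omega=\{-1,0,1\}$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\hs{\cdot}$ for the Hilbert--Schmidt norm of a matrix or tensor. All projections are orthogonal.

\subsection{The Gaussian channel}
Our main tool is Eldan's stochastic localization \cite{eldan13}. Its use for decomposing a measure at a small cost in entropy comes from \cite{eldan20}, and we follow the formulation of El Alaoui and Montanari \cite{em}.

Let $x$ be a random element of $\Omega^d$, let $(b_t)$ be an independent Brownian motion in $\rr^d$, and put $h_t=tx+b_t$. The conditional law of $x$ given $(h_s)_{s\le t}$ depends only on $h_t$. It gives the point $z$ a mass proportional to
\begin{equation}\label{posterior}
\pp(x=z)\exp\bigl(\ip{h_t,z}-t|z|^2/2\bigr).
\end{equation}
Let $m_t$, $\Sigma_t$ and $\kappa_t$ be the mean, the covariance matrix and the third central moment tensor of this law. Write $\kappa_{t,c}$ for the matrix obtained by setting the last index of $\kappa_t$ equal to $c$. There is a Brownian motion $W$ such that
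\begin{equation}\label{sde}
d\Sigma_t=\sum_{c=1}^d\kappa_{t,c}\,dW_t^c-\Sigma_t^2\,dt.
\end{equation}
For $L>0$, let $Q_t$ be the spectral projection of $\Sigma_t$ on $[0,L]$, and let $\kappa_t^L$ be the conditional third moment tensor of $Q_t(x-m_t)$.

\begin{lmm}\label{channel}
Whatever the law of $x$,
\[
\ee\int_0^\infty\tr\Sigma_t^2\,dt\le d,\qquad \ee\int_0^\infty\hs{\kappa_t^L}^2\,dt\le 2(1+L)^2d.
\]
Moreover, $\ee|\ip{x-m_t,w}|^r\le C_r(|w|/\sqrt t)^r$ for all $w\in\rr^d$, $t>0$ and $r\ge1$.
\end{lmm}
\begin{proof}
The coefficients in \eqref{sde} are bounded. Taking the trace and the expectation gives the first bound, since $\tr\Sigma_0\le d$.

Put $Z_t=(I+\Sigma_t)^{-1}$. By It\^o's formula, the drift of $\log\det(I+\Sigma_t)$ is
\[
-\tr(Z_t\Sigma_t^2)-\frac12\sum_c\tr(Z_t\kappa_{t,c}Z_t\kappa_{t,c}).
\]
In an eigenbasis of $\Sigma_t$ one sees that the last sum is at least $(1+L)^{-2}\hs{\kappa_t^L}^2$. The process $\log\det(I+\Sigma_t)$ is nonnegative and starts below $\tr\Sigma_0$. This gives the second bound.

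Finally, $x-m_t=-(b_t-\ee[b_t\mid h_t])/t$. The moment bound follows from Jensen's inequality.
\end{proof}

\subsection{Two further tools}
We write $H$, $\mathrm I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. For probability measures $\mu,\nu$ and an event $\mb$, the data processing inequality gives
\begin{equation}\label{entropy}
\mu(\mb)\log\frac1{\nu(\mb)}\le \mathrm{KL}(\mu\,\|\,\nu)+\log2.
\end{equation}
We also need the Bourgain--Tzafriri restricted invertibility theorem. The following is a special case of the version of Spielman and Srivastava.
\begin{thm}[\cite{ss}]\label{invert}
Let $Q$ be a projection of rank $R\ge1$ on $\rr^N$, and let $0<\gamma<1$. There is a set $U$ of at least $\lfloor(1-\gamma)^2R\rfloor$ coordinates such that $|Qw|^2\ge\gamma^2(R/N)|w|^2$ for every $w$ supported on $U$.
\end{thm}

\section{The main result}
\subsection{The exponent for codegrees}
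From now on, $(\eta_n)$ denotes an arbitrary sequence of nonnegative numbers tending to zero. For a symmetric $n\times n$ matrix $B$, let $\ma_n(B,\alpha)$ be the event that
\[
|(A^2)_{ij}-B_{ij}|\le\eta_n\sqrt n\quad\text{for at least }\alpha\binom n2\text{ pairs }i<j.
\]
\begin{thm}\label{main}
For every $p\in(0,1)$ and $\alpha\in[0,1]$,
\[
\lim_{n\to\infty}\frac1{n^2}\log\sup_B\pp(\ma_n(B,\alpha))=\frac\alpha2\log\max\{p,1-p\}.
\]
\end{thm}
Thus the exponent is the same at every precision from exact equality up to $o(\sqrt n)$. This range cannot be enlarged, because a positive proportion of the codegrees typically lie within $\eta\sqrt n$ of $np^2$ when $\eta>0$ is fixed.

\subsection{The regularity theorem}
Call a subset of $\rr$ a {\it $(K,\eta)$-window} if it is a union of at most $K$ intervals, each of length at most $\eta\sqrt n$. Suppose that we are given a $d\times d$ matrix $J$ and a window $T_{ij}$ for each ordered pair $i\ne j$. We say that $x=(x_1,\ldots,x_n)\in(\Omega^d)^n$ {\it locks} the pair $(i,j)$ if $\ip{x_i,Jx_j}\in T_{ij}$.

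\begin{thm}\label{regularity}
For every integer $K\ge1$ and every $\ep\in(0,1)$ there are $\eta>0$ and $n_0$ with the following property. Let $n\ge n_0$, $d\le Kn$ and $\|J\|\le1$, and let the $T_{ij}$ be $(K,\eta)$-windows. Then $(\Omega^d)^n$ can be partitioned into at most $e^{\ep n^2}$ classes. For each class there are vectors $m_1,\ldots,m_n$ and projections $P_1,\ldots,P_n$ on $\rr^d$ such that every member $x$ satisfies:
\begin{enumerate}[\textup{(}a\textup{)}]
\item $\sum_i|(I-P_i)(x_i-m_i)|^2\le\ep n^2$;
\item all but at most $\ep n^2$ of the pairs $(i,j)$ locked by $x$ satisfy $\hs{P_iJP_j}^2\le\ep n$.
\end{enumerate}
\end{thm}
In words, within a class each row stays near an affine subspace, and locked pairs of rows have nearly $J$-orthogonal subspaces.

The idea of the proof is to compare two amounts of information. Under any law for $x$, once a small proportion of the rows has been revealed, two typical rows share a bounded amount of information. On the other hand, locking two rows whose subspaces are not nearly orthogonal takes an amount that tends to infinity as $\eta\to0$. The second statement is the heart of the matter, and we prove it first.

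\subsection{An anti-concentration lemma}
Let $x,y$ be independent random elements of $\Omega^d$, with arbitrary laws. Let $t$ be uniform on $[\tau,2\tau]$ and let $b,b'$ be Brownian motions, all five objects being independent. Put
\[
h=tx+b_t,\qquad g=ty+b'_t.
\]
Let $\Sigma^x$ be the conditional covariance of $x$ given $(t,h)$, and let $P^x$ be its spectral projection on $[\lambda,\infty)$. Define $\Sigma^y$ and $P^y$ in the same way from $(t,g)$.

\begin{lmm}\label{anti}
For all $K,\tau,\lambda,\ep,\delta>0$ there are $\eta>0$ and $n_0$ such that the following holds. If $n\ge n_0$, $d\le Kn$, $\|J\|\le1$, and $T$ is an interval of length at most $\eta\sqrt n$, then
\[
\pp\bigl(\ip{x,Jy}\in T,\ \hs{P^xJP^y}^2>\ep n\bigr)\le\delta.
\]
\end{lmm}
The closest earlier result that we know is due to Rao and Yehudayoff \cite{ry}. They prove sharp anti-concentration for $\ip{x,y}$ when $x$ and $y$ are uniform on subsets of $\{\pm1\}^d$ whose sizes have product at least $2^{(1+c)d}$. Lemma \ref{anti} assumes nothing about the entropies. The decoupling in its last step is a standard device, used for instance in \cite{ctv}.

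\begin{proof}
Constants $C$ and terms $o(1)$ depend on the listed parameters, but not on $d$, $J$, $T$ or the laws of $x$ and $y$. Let $m,\kappa,Q,\kappa^L$ be the objects of Section 1.2 for $x$ at time $t$, and let $m^y=\ee[y\mid t,g]$. Since $t$ has density $1/\tau$, Lemma \ref{channel} gives
\begin{equation}\label{averaged}
\ee\tr(\Sigma^x)^2+\ee\tr(\Sigma^y)^2\le Cn,\qquad\ee\hs{\kappa^L}^2\le C(1+L)^2n.
\end{equation}
Using fresh randomness, draw $y'$ from the conditional law of $y$ given $(t,g)$, and put
\[
v=n^{-1/2}J(y-y').
\]
Then $|v|^2\le4K$, and given $t$ the vector $v$ is independent of $(x,h)$. Write $y-y'=(y-m^y)-(y'-m^y)$ and apply the last part of Lemma \ref{channel} to both terms. This shows that, for every fixed $w$,
\begin{equation}\label{vmoments}
\ee\bigl[|\ip{v,w}|^r\mid t\bigr]\le C_r(|w|/\sqrt n)^r.
\end{equation}
We will prove that $\zeta:=\ip{x-m,v}$ is approximately Gaussian given $(t,h,v)$.

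\smallskip
{\it Step 1: the third cumulant is small.} Let $L\ge1$, $\zeta_1=\ip{Q(x-m),v}$ and $\zeta_2=\zeta-\zeta_1$. Condition on $(t,x,h)$ and use \eqref{vmoments}. Since $|x-m|\le2\sqrt{Kn}$, each moment of $\zeta$, $\zeta_1$ and $\zeta_2$ is bounded by a constant. Also, by \eqref{averaged},
\[
\ee\zeta_2^2\le\frac Cn\,\ee\tr\bigl((I-Q)\Sigma^x\bigr)\le\frac C{Ln}\,\ee\tr(\Sigma^x)^2\le\frac CL.
\]
As $\zeta^3-\zeta_1^3=\zeta_2(\zeta^2+\zeta\zeta_1+\zeta_1^2)$, the Cauchy--Schwarz inequality gives $\ee(\zeta^3-\zeta_1^3)^2\le CL^{-1/2}$.

The conditional expectations of $\zeta^3$ and $\zeta_1^3$ given $(t,h,v)$ are $\kappa[v,v,v]$ and $\kappa^L[v,v,v]$. Let $\tilde v$ be an independent copy of $v$ given $t$. Then
\begin{align*}
\ee\bigl[\kappa^L[v,v,v]^2\mid t,h\bigr]&=\bigl\langle\kappa^L\otimes\kappa^L,\ee[v^{\otimes6}\mid t]\bigr\rangle\\
&\le\hs{\kappa^L}^2\,\ee\bigl[\ip{v,\tilde v}^6\mid t\bigr]^{1/2}\le Cn^{-3/2}\hs{\kappa^L}^2,
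\end{align*}
where the last step is \eqref{vmoments} with $w=\tilde v$. Using \eqref{averaged} and taking $L=n^{1/5}$, we get
\begin{equation}\label{third}
\ee\,\kappa[v,v,v]^2\le C(L^{-1/2}+L^2n^{-1/2})\le Cn^{-1/10}.
\end{equation}

\smallskip
{\it Step 2: the conditional law is nearly Gaussian.} Let
\[
\Lambda(s)=\log\ee[e^{s\zeta}\mid t,h,v],\qquad u=\Lambda''(0)=\ip{v,\Sigma^xv}.
\]
By \eqref{posterior}, tilting the conditional law of $x$ by $e^{s\zeta}$ is the same as replacing $h$ by $h+sv$. Hence $\Lambda'''(s)$ is $\kappa[v,v,v]$ evaluated at $h+sv$.

Given $(t,x,v)$, the vector $h$ has law $N(tx,tI)$. For $|s|\le1$, the density of $N(tx+sv,tI)$ with respect to this law has second moment $e^{s^2|v|^2/t}\le e^{4K/\tau}$. So \eqref{third} and the Cauchy--Schwarz inequality give $\ee|\Lambda'''(s)|\le Cn^{-1/20}$. By Taylor's formula,
\begin{equation}\label{mgf}
\ee\sup_{|s|\le1}|\Lambda(s)-us^2/2|\le\int_{-1}^1\ee|\Lambda'''(s)|\,ds=o(1).
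\end{equation}
Convergence of moment generating functions on $[-1,1]$ implies weak convergence. Fix $0<a<a'$. By a subsequence argument, the Kolmogorov distance between the conditional law of $\zeta$ and $N(0,u)$ tends to zero with the supremum in \eqref{mgf}, uniformly over $u\in[a,a']$. Since $\ee u=\ee\zeta^2\le C$, it follows that
\begin{equation}\label{smallball}
\pp\bigl(u\ge a,\ |\ip{x,v}|\le\eta\bigr)\le\frac{\eta}{\sqrt a}+\frac C{a'}+o(1),
\end{equation}
where the last term may also depend on $a$ and $a'$.

\smallskip
{\it Step 3: the variance is not small.} Let $\mg$ be the $\sigma$-field generated by $(t,h,g)$, and let $M=J^TP^xJ$, so that $0\preceq M\preceq I$. Since $\Sigma^x\succeq\lambda P^x$, we have $u\ge\lambda Z/n$, where
\[
Z=\ip{y-y',M(y-y')}=\ip{y,My}+\ip{y',My'}-2\ip{y,My'}.
\]
Given $\mg$, the vectors $y,y'$ are independent with mean $m^y$ and covariance $\Sigma^y$. Therefore
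\begin{equation}\label{meanz}
\ee[Z\mid\mg]=2\tr(M\Sigma^y)\ge2\lambda\hs{P^xJP^y}^2.
\end{equation}
We claim that $\ee\var(Z\mid\mg)\le Cn^{3/2}$. Given $t$, the matrix $M$ is independent of $(y,b'_t)$. So the quantity
\[
\ip{g,Mg}-t\tr M-t^2\ip{y,My}=2t\ip{My,b'_t}+\ip{b'_t,Mb'_t}-t\tr M
\]
has second moment at most $Cn$. Thus $\ee\var(\ip{y,My}\mid\mg)\le Cn$, and likewise for $y'$. Next,
\[
\ip{y,My'}-\ip{m^y,Mm^y}=\ip{y-m^y,My'}+\ip{Mm^y,y'-m^y}
\]
has conditional second moment at most $4d\|\Sigma^y\|$, and $\ee\|\Sigma^y\|\le C\sqrt n$ by \eqref{averaged}. This proves the claim.

Let $\mb\in\mg$ be the event that $\hs{P^xJP^y}^2>\ep n$, and put $a=\lambda^2\ep$. By \eqref{meanz} and Chebyshev's inequality, $\pp(\mb,\,u<a)=o(1)$.

\smallskip
{\it Step 4: decoupling.} Given $\mg$ and $x$, the vectors $y,y'$ are still independent and identically distributed. By the Cauchy--Schwarz inequality, Step 3 and \eqref{smallball},
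\begin{align*}
\pp(\mb,\ \ip{x,Jy}\in T)^2&\le\pp(\mb,\ \ip{x,Jy}\in T,\ \ip{x,Jy'}\in T)\\
&\le\pp(\mb,\ |\ip{x,v}|\le\eta)\le\frac\eta{\sqrt a}+\frac C{a'}+o(1).
\end{align*}
Choose $a'$ large and $\eta$ small, and then $n_0$ large.
\end{proof}

\subsection{Proof of Theorem \ref{regularity}}
Call a set a {\it cell} if it consists of all $x$ that satisfy (a) and (b) for some fixed choice of the $m_i$ and $P_i$. It suffices to prove the following claim: for every nonempty $\ma\subseteq(\Omega^d)^n$, some cell contains a proportion at least $\frac14e^{-\ep n^2/2}$ of $\ma$. Indeed, applying the claim repeatedly to the part not yet covered exhausts $(\Omega^d)^n$ in $O(Kn^2e^{\ep n^2/2})$ steps.

Let $x$ be uniform on $\ma$. Put $\tau=\ep/(12K)$ and $\lambda=\ep/(4K)$. We begin with the pinning argument of Montanari \cite{montanari} and Raghavendra and Tan \cite{rt}. Let $j_1,\ldots,j_\ell$ be independent uniform indices, where $\ell=\lceil\tau n\rceil$. For each $i$ and each value of these indices, the chain rule gives
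\[
\sum_{s=1}^{\ell}\mathrm I(x_i;x_{j_s}\mid x_{j_1},\ldots,x_{j_{s-1}})\le H(x_i)\le2Kn.
\]
Sum over $i$ and average over the indices and over $s$. We obtain a set $S$ of at most $\tau n$ indices such that, with $x_S=(x_i)_{i\in S}$,
\begin{equation}\label{pinning}
\sum_{i\ne j}\mathrm I(x_i;x_j\mid x_S)\le2Kn^2/\tau.
\end{equation}

Let $t$ be uniform on $[\tau,2\tau]$, and let $h_i=tx_i+b^{(i)}_t$ with independent Brownian motions $b^{(i)}$. Put $Y=(t,x_S,h_1,\ldots,h_n)$. By the formula for the capacity of a Gaussian channel,
\begin{equation}\label{info}
\mathrm I(x;Y)\le H(x_S)+\frac{nd}2\log(1+2\tau)\le3K\tau n^2=\ep n^2/4.
\end{equation}
Let $m_i$ and $\Sigma_i$ be the conditional mean and covariance of $x_i$ given $(t,x_S,h_i)$. Note that we do not condition on the other $h_j$. Let $P_i$ be the spectral projection of $\Sigma_i$ on $[\lambda,\infty)$. These objects are functions of $Y$, and they define a cell $\mc_Y$.

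We have $\ee|(I-P_i)(x_i-m_i)|^2=\ee\tr((I-P_i)\Sigma_i)\le\lambda d\le\ep n/4$. So $x$ violates (a) with probability at most $1/4$.

For $i\ne j$, let $\mb_{ij}$ be the event that $x$ locks $(i,j)$ and $\hs{P_iJP_j}^2>\ep n$. Let $\mu$ be the law of $(t,x_S,x_i,h_i,x_j,h_j)$. Let $\nu$ be defined in the same way, except that $x_i$ and $x_j$ are drawn independently from their conditional laws given $x_S$. Then $\mathrm{KL}(\mu\,\|\,\nu)=\mathrm I(x_i;x_j\mid x_S)$. Fix $\delta<1/K$ and take $\eta,n_0$ from Lemma \ref{anti}. That lemma, applied for each value of $x_S$, gives $\nu(\mb_{ij})\le K\delta$. By \eqref{entropy} and \eqref{pinning},
\[
\sum_{i\ne j}\pp(\mb_{ij})\le\frac{(2K/\tau+1)n^2}{\log(1/(K\delta))}.
\]
Choose $\delta$, depending only on $K$ and $\ep$, so that this is at most $\ep n^2/4$. Then $x$ violates (b) with probability at most $1/4$.

Thus $\pp(x\in\mc_Y)\ge1/2$. Let $x'$ be uniform on $\ma$ and independent of $Y$. By \eqref{entropy} and \eqref{info}, $\pp(x'\in\mc_Y)\ge\frac14e^{-\ep n^2/2}$. Some value of $Y$ therefore gives the required cell. \qed

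\subsection{Proof of the upper bound in Theorem \ref{main}}
When the windows are $(K,\eta_n)$-windows with $K$ fixed, Theorem \ref{regularity} applies with some $\ep=\ep_n\to0$. We use it in this form from now on. All error terms are uniform over $J$, the windows and the classes.

The rows of an adjacency matrix share their entries, so we first pass from rows to independent variables. We do this in the generality needed in Section 4. Fix $k\ge1$ and attach $k$ variables to each unordered pair of vertices. Together they form a vector $\xi\in\Omega^N$, where $N=k\binom n2$. Let $R_i:\rr^N\to\rr^{kn}$ be a map that lists, in some fixed order, the $k(n-1)$ variables at the vertex $i$ together with $k$ zeros. Then
\[
R_iR_i^T\preceq I,\qquad\sum_iR_i^TR_i=2I.
\]
We say that $\xi$ locks a pair if $(R_1\xi,\ldots,R_n\xi)$ does.

\begin{lmm}\label{affine}
The set $\Omega^N$ can be partitioned into $e^{o(n^2)}$ classes, each with a projection $\Pi$ on $\rr^N$, so that any two members $\xi,\xi'$ of a class satisfy
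\begin{equation}\label{near}
|(I-\Pi)(\xi-\xi')|^2=o(N).
\end{equation}
The matrices $\Gamma_i=R_i\Pi R_i^T$ satisfy $0\preceq\Gamma_i\preceq I$ and $\sum_i\tr\Gamma_i=2\operatorname{rank}\Pi$. For every member $\xi$,
\begin{equation}\label{orth}
\sum_{(i,j)\text{ locked by }\xi}\tr(\Gamma_iJ\Gamma_jJ^T)=o(n^3).
\end{equation}
\end{lmm}
\begin{proof}
Use the partition given by Theorem \ref{regularity}. For a given class, let $\Pi$ be the spectral projection of $\Delta=\sum_iR_i^T(I-P_i)R_i$ on $[0,\sqrt\ep]$. By (a), $\ip{\xi-\xi',\Delta(\xi-\xi')}\le4\ep n^2$. Since $\Delta\succeq\sqrt\ep\,(I-\Pi)$, this gives \eqref{near}. The next two assertions follow from the properties of the $R_i$.

Put $e_i=\tr((I-P_i)\Gamma_i)$. Then $\sum_ie_i=\tr(\Delta\Pi)\le\sqrt\ep N$. Writing $J=P_iJP_j+(I-P_i)J+P_iJ(I-P_j)$, we get
\[
\tr(\Gamma_iJ\Gamma_jJ^T)^{1/2}=\hs{\Gamma_i^{1/2}J\Gamma_j^{1/2}}\le\hs{P_iJP_j}+\sqrt{e_i}+\sqrt{e_j}.
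\]
Now \eqref{orth} follows from (b), because each exceptional pair contributes at most $kn$.
\end{proof}

The next lemma is an approximate form of Odlyzko's observation \cite{odlyzko} that a subspace of dimension $D$ contains at most $2^D$ sign vectors.

\begin{lmm}\label{count}
Let $N\to\infty$. Suppose that all pairs of elements of $\mc\subseteq\Omega^N$ satisfy \eqref{near}, where $\Pi$ has rank $D$. Then there is a set $U$ of at least $N-D-o(N)$ coordinates such that each assignment of values outside $U$ extends to at most $e^{o(N)}$ elements of $\mc$. In particular, if $\xi$ has independent coordinates whose atoms have mass at most $\rho$, then
\[
\pp(\xi\in\mc)\le\rho^{|U|}e^{o(N)}\le\rho^{N-D}e^{o(N)}.
\]
\end{lmm}
\begin{proof}
Bound the right side of \eqref{near} by $\gamma^4N$, where $0<\gamma\to0$. If $N-D\le\gamma N$, let $U$ be empty. Otherwise apply Theorem \ref{invert} to $I-\Pi$. Two elements of $\mc$ that agree outside $U$ then satisfy $\gamma^3|\xi-\xi'|^2\le\gamma^4N$, so they differ in at most $\gamma N$ coordinates. A Hamming ball of that radius has $e^{o(N)}$ elements.
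\end{proof}

Now take $k=1$, $J=I$, and let $R_i\xi$ be the $i$th row of $A$. Let $T_{ij}$ be the interval of radius $\eta_n\sqrt n$ around $B_{ij}$.

\begin{lmm}\label{dimension}
If a class of Lemma \ref{affine} meets $\ma_n(B,\alpha)$, then its projection has rank $D\le(1-\alpha)N+o(N)$.
\end{lmm}
\begin{proof}
Let $\ell_{is}=(\Gamma_i)_{ss}$. For $i\ne s$ this is the diagonal entry of $\Pi$ at the pair $\{i,s\}$, so $\ell_{is}=\ell_{si}\ge0$ and $\sum_{i,s}\ell_{is}=2D$. Fix $\gamma>0$ and put $w_i=(\tr\Gamma_i+\gamma n)^{1/2}$. For all $i,j$ we have $\tr(\Gamma_i\Gamma_j)\le\min\{\tr\Gamma_i,\tr\Gamma_j\}\le w_iw_j$. Take a member of the class that lies in $\ma_n(B,\alpha)$. Use \eqref{orth} for the pairs that it locks, and the last bound for all other pairs. This gives
\[
\Bigl\|\sum_i\frac{\Gamma_i}{w_i}\Bigr\|_{\mathrm{HS}}^2=\sum_{i,j}\frac{\tr(\Gamma_i\Gamma_j)}{w_iw_j}\le(1-\alpha)n^2+o(n^2).
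\]
For a lower bound, keep only the diagonal entries. By the Cauchy--Schwarz inequality and $w_s/w_i+w_i/w_s\ge2$,
\[
\sum_s\Bigl(\sum_i\frac{\ell_{is}}{w_i}\Bigr)^2\ge\frac{\bigl(\sum_{i,s}\ell_{is}w_s/w_i\bigr)^2}{\sum_sw_s^2}\ge\frac{(2D)^2}{2D+\gamma n^2}\ge2D-\gamma n^2.
\]
Since $\gamma$ is arbitrary, the lemma follows.
\end{proof}

Let $\rho=\max\{p,1-p\}$. By Lemmas \ref{count} and \ref{dimension}, every class that meets $\ma_n(B,\alpha)$ has probability at most $\rho^{\alpha N}e^{o(n^2)}$. There are $e^{o(n^2)}$ classes, so the upper bound in Theorem \ref{main} is proved.

\subsection{Proof of the lower bound in Theorem \ref{main}}
Fix a set $V$ of $\lfloor n\sqrt{1-\alpha}\rfloor$ vertices. The number of pairs not contained in $V$ lies between $\alpha N$ and $\alpha N+O(n)$.

If $p\le1/2$, require that none of these pairs be an edge. Each of them then has codegree zero, so $\ma_n(0,\alpha)$ occurs.

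If $p>1/2$, require that all of them be edges. Their codegrees are then determined by the degree sequence. Some degree sequence has conditional probability at least $n^{-n}$, and we choose $B$ accordingly.

In both cases the probability is at least $\rho^{\alpha N}e^{-O(n\log n)}$. \qed

\section{Conditional distributions}
The construction above is not the only optimal one. Take countably many disjoint measurable subsets of $[0,1]$, and match each of them either with itself or with another one of the same measure. Let $f$ be the graphon that equals $1$ on the products of matched sets and $0$ elsewhere. Thus $f$ is a disjoint union of cliques and balanced complete bipartite graphs. Let $\mm_{p,\alpha}$ be the set of graphons $pf$, where $f$ has this form and $\iint f=1-\alpha$.

In each of these graphons, the pairs with no common neighbors have measure $\alpha$. The next theorem shows that no choice of $B$ leads to any other optimal structure.

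\begin{thm}\label{conditional}
Let $p<1/2$ and $0<\alpha<1$. Suppose that the events $\ma_n=\ma_n(B_n,\alpha)$ attain the exponent in Theorem \ref{main}. Then for every $\gamma>0$ there is $c>0$ such that, for all large $n$,
\[
\pp\bigl(\delta_\Box(G(n,p),\mm_{p,\alpha})\ge\gamma\mid\ma_n\bigr)\le e^{-cn^2}.
\]
\end{thm}
\begin{proof}
Suppose not. Then along a subsequence, the graphs in $\ma_n$ at distance at least $\gamma$ from $\mm_{p,\alpha}$ have total probability $(1-p)^{\alpha N+o(N)}$. The same is true of the set $\mc$ of such graphs in a suitable class of Lemma \ref{affine}.

Let $U$ be given by Lemma \ref{count}. That lemma and Lemma \ref{dimension} force $|U|=\alpha N+o(N)$. Let $F$ be the graph formed by the pairs outside $U$, and write $\xi=\xi_F+\xi_U$ according to the coordinates. For any $\theta\ge0$ and any event $\mb$ determined by $\xi_F$, Lemma \ref{count} gives
\begin{equation}\label{transfer}
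\pp\bigl(\mb,\ |\xi_U|^2\ge\theta N\mid\mc\bigr)\le\pp(\mb)\Bigl(\frac p{1-p}\Bigr)^{\theta N}e^{o(N)}.
\end{equation}
Hence, given $\mc$, we have $|\xi_U|=o(n)$ with probability tending to one. By Hoeffding's inequality and a union bound over the $4^n$ pairs of vertex sets, a fixed deviation of $\xi_F$ from $pF$ in the cut norm has exponentially small probability in $n^2$. So \eqref{transfer} shows that $\mc$ contains graphs at cut distance $o(1)$ from $pF$.

Next we claim that
\begin{equation}\label{full}
\sum_{e\in F}(1-\Pi_{ee})=o(N).
\end{equation}
Fix $\xi^0\in\mc$ and let $\phi=|(I-\Pi)(\xi_F-\xi^0)|$. By \eqref{near}, given $\mc$ we have $\phi=o(n)$ with probability tending to one. Without conditioning, $\ee\phi^2\ge p(1-p)\sum_{e\in F}(1-\Pi_{ee})$. Since $\phi$ is a convex $1$-Lipschitz function of $\xi_F$, Talagrand's inequality \cite{talagrand} says that it deviates from its median by $s$ or more with probability at most $4e^{-s^2/4}$. If \eqref{full} failed, there would be $c'>0$ such that $\pp(\phi\le c'n)$ is exponentially small in $n^2$ along a subsequence. This contradicts \eqref{transfer}.

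Let $E_i$ be the coordinate projection on the neighborhood of $i$ in $F$, and let $f_i=\tr(E_i(I-\Gamma_i))$. Then $\sum_if_i=o(n^2)$ by \eqref{full}, and $\hs{(I-\Gamma_i)E_i}^2\le f_i$. Therefore
\[
\hs{E_iE_j}\le\hs{\Gamma_i\Gamma_j}+\sqrt{f_i}+\sqrt{f_j}\le\tr(\Gamma_i\Gamma_j)^{1/2}+\sqrt{f_i}+\sqrt{f_j}.
\]
The square of the left side is the codegree of $i$ and $j$ in $F$. By \eqref{orth}, a proportion at least $\alpha-o(1)$ of the pairs have codegree $o(n)$ in $F$.

By compactness of the space of graphons, we may assume that $F$ converges to a graphon $f$. Put $d(x)=\int f(x,z)\,dz$ and $c(x,y)=\int f(x,z)f(y,z)\,dz$. For graphons, convergence in the cut norm implies convergence in the operator norm, and hence $L^2$ convergence of the codegree functions. Thus $\iint f=1-\alpha$, and $\{c>0\}$ has measure at most $1-\alpha$. Since $c(x,y)\le\min\{d(x),d(y)\}$, the computation in Lemma \ref{dimension} gives, with integrals over $\{d>0\}$,
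\[
1-\alpha\ge\iint\frac{c(x,y)\,dx\,dy}{\sqrt{d(x)d(y)}}\ge\frac1{1-\alpha}\biggl(\iint f(x,z)\sqrt{\frac{d(z)}{d(x)}}\,dx\,dz\biggr)^2\ge1-\alpha.
\]
So equality holds throughout.

Equality in the first step means that $c(x,y)=d(x)=d(y)$ for almost every pair with $c(x,y)>0$. For such a pair, $f(x,\cdot)$ and $f(y,\cdot)$ are the same indicator function. Almost every $x$ with $d(x)>0$ has $c(x,y)>0$ on a set of $y$ of positive measure. Up to a null set, therefore, $\{d>0\}$ splits into countably many sets of positive measure on which the rows of $f$ coincide, and rows from different sets have disjoint supports. By symmetry, $f$ equals $0$ or $1$ on each product of these sets, and each set is joined to exactly one set. Equality in the last step shows that joined sets have equal measure. Hence $pf\in\mm_{p,\alpha}$, which contradicts the definition of $\mc$.
\end{proof}

\section{Application to Hadamard matrices and normal matrices}
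\subsection{Brief history of the problems}
A Hadamard matrix is an $n\times n$ sign matrix with orthogonal rows. Revealing the rows one at a time and using Odlyzko's observation shows that there are at most $2^{n(n+1)/2}$ of them. Ferber, Jain and Zhao \cite{fjz} improved this to $2^{(1-c)n^2/2}$ for a small constant $c>0$. They conjectured the bound $2^{O(n\log n)}$, and singled out $2^{o(n^2)}$ as a goal that would need new ideas.

Let $\nu_n$ be the probability that a uniformly random sign matrix $M$ is normal, that is, $MM^T=M^TM$. Symmetric matrices give $\nu_n\ge2^{-n(n-1)/2}$. Deneanu and Vu \cite{dv} proved that $\nu_n\le2^{-(0.302+o(1))n^2}$, and conjectured that the lower bound has the right exponent. Their constant was slightly improved in \cite{fjz}. We are not aware of better bounds for either problem.

\subsection{Prescribed Gram matrices}
By Theorem \ref{main}, prescribing the cheapest one per cent of the codegrees of $G(n,1/2)$ costs one per cent of its entropy. The next theorem shows that prescribing a quasirandom one per cent costs all of it. Below, $\mathbf 1$ is the vector of ones.

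\begin{thm}\label{gram}
Fix $K\ge1$ and $\alpha\in(0,1]$. Let $E$ be the adjacency matrix of a graph on $n$ vertices with $\|E-\alpha\mathbf 1\mathbf 1^T\|=o(n)$, let $d\le Kn$, and let the $T_{ij}$ be $(K,\eta_n)$-windows. Then at most $e^{o(n^2)}$ matrices $X\in\Omega^{n\times d}$ satisfy $(XX^T)_{ij}\in T_{ij}$ for all but $\eta_nn^2$ of the pairs with $E_{ij}=1$.
\end{thm}
\begin{proof}
Adding zero columns, we may assume that $d=Kn$. Apply Theorem \ref{regularity} to the rows, with $J=I$, and consider a class that contains such a matrix. Put $\Theta_{ij}=\tr(P_iP_j)\le d$. By (b), $\sum_{i,j}E_{ij}\Theta_{ij}=o(n^3)$. The matrix $\Theta$ is positive semidefinite with trace at most $nd$, so
\[
\Bigl|\sum_{i,j}(E_{ij}-\alpha)\Theta_{ij}\Bigr|\le\|E-\alpha\mathbf 1\mathbf 1^T\|\tr\Theta=o(n^3).
\]
Hence $\hs{\sum_iP_i}^2=\sum_{i,j}\Theta_{ij}=o(n^3)$, and $\sum_i\tr P_i\le\sqrt d\,\hs{\sum_iP_i}=o(n^2)$.

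By (a), the class satisfies \eqref{near} with $N=nd$ and $\Pi=P_1\oplus\cdots\oplus P_n$, which has rank $o(n^2)$. By Lemma \ref{count}, the class has $e^{o(n^2)}$ elements.
\end{proof}

\begin{cor}\label{hadamard}
There are at most $2^{o(n^2)}$ Hadamard matrices of order $n$, symmetric designs on $n$ points, and strongly regular graphs on $n$ vertices. For fixed $K$, the same holds for graphs whose codegrees take at most $K$ distinct values.
\end{cor}
\begin{proof}
In each case the off-diagonal entries of $XX^T$ take a bounded number of values, which can be chosen in $n^{O(1)}$ ways. Apply Theorem \ref{gram} to the complete graph.
\end{proof}

Since the theorem tolerates errors, it also determines the far end of a lower tail. Let $S$ be the Seidel matrix of $G(n,1/2)$, with zero diagonal and entries $\pm1$ recording the edges. Then $\tr S^4$ is typically $(2+o(1))n^3$, and it is always at least $n(n-1)^2$.

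\begin{cor}\label{fourcycle}
We have
\[
\lim_{\eta\downarrow0}\limsup_{n\to\infty}\frac1{n^2}\log\pp\bigl(\tr S^4\le(1+\eta)n^3\bigr)=-\frac{\log2}2,
\]
and the same holds with $\liminf$.
\end{cor}
\begin{proof}
For the upper bound, it suffices to treat an arbitrary sequence $\eta=\eta_n\to0$. On the event in question,
\[
\sum_{i\ne j}(S^2)_{ij}^2=\tr S^4-n(n-1)^2=o(n^3).
\]
So all but $o(n^2)$ entries of $S^2$ are $o(\sqrt n)$. By Theorem \ref{gram}, the event contains at most $e^{o(n^2)}$ graphs.

For the lower bound one graph is enough. Take a prime $q\equiv1\pmod4$ with $n\le q=n+o(n)$. The Paley conference matrix of order $q+1$ is symmetric and has norm $\sqrt q$. Any $n\times n$ principal submatrix $S$ is a Seidel matrix with $\tr S^4\le q\tr S^2\le qn^2$.
\end{proof}

\subsection{Indefinite identities}
We return to the setting of Lemma \ref{affine}, with $k$ variables on each pair of vertices. Let $q$ be a fixed real $k\times k$ matrix that is symmetric or antisymmetric. Let $r(q)$ be the largest dimension of a subspace of $\rr^k$ on which the bilinear form $q$ vanishes. Put $J=q\otimes I_n$.

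\begin{thm}\label{indefinite}
Let $\xi\in\Omega^N$ have independent coordinates whose atoms have mass at most $\rho$. Then, uniformly over all real matrices $B$,
\[
\pp\Bigl(\sum_{i\ne j}\bigl(\ip{R_i\xi,JR_j\xi}-B_{ij}\bigr)^2\le\eta_nn^3\Bigr)\le\rho^{(k-r(q))n^2/2}e^{o(n^2)}.
\]
\end{thm}
\begin{proof}
We may assume that $\|q\|\le1$. Write $r=r(q)$. Take windows of radius $\eta_n^{1/4}\sqrt n$ around the $B_{ij}$. On the event in question, all but $o(n^2)$ pairs are locked. Consider a class of Lemma \ref{affine} that meets the event. Let $D=\operatorname{rank}\Pi$ and $\Gamma=n^{-1}\sum_i\Gamma_i$. Then
\[
0\preceq\Gamma\preceq I,\qquad\tr\Gamma=2D/n,\qquad\tr(\Gamma J\Gamma J^T)=o(n).
\]
Fix $\gamma>0$. Let $P$ be the spectral projection of $\Gamma$ on $[\gamma,1]$, and let $V$ be its range. Then $\hs{PJP}^2\le\gamma^{-2}\tr(\Gamma J\Gamma J^T)=o(n)$.

If $q$ is symmetric, one of $\pm q$ has $k-r$ positive eigenvalues. If $q$ is antisymmetric, the Hermitian matrix $\sqrt{-1}\,q$ has $k-r$ positive eigenvalues. In both cases there is a subspace of $\mathbb C^{kn}$ of dimension $(k-r)n$ on which $|w^*Jw|\ge c|w|^2$, where $c>0$ depends only on $q$. This subspace meets the complexification of $V$ in dimension at least $\dim V-rn$. Summing over an orthonormal basis of the intersection gives $\hs{PJP}^2\ge c^2(\dim V-rn)$. Therefore
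\[
2D/n=\tr\Gamma\le\dim V+\gamma kn\le rn+\gamma kn+o(n).
\]
Since $\gamma$ is arbitrary, $D\le rn^2/2+o(n^2)$. Apply Lemma \ref{count} and sum over the classes.
\end{proof}

\begin{cor}\label{normal}
Let $M$ be a uniformly random $n\times n$ sign matrix. Then
\[
\pp\bigl(\hs{MM^T-M^TM}^2\le\eta_nn^3\bigr)=2^{-(1/2+o(1))n^2}.
\]
In particular, $\nu_n=2^{-(1/2+o(1))n^2}$.
\end{cor}
\begin{proof}
Attach the variables $M_{ij}$ and $M_{ji}$ to the pair $\{i,j\}$. Let $R_i\xi$ be the $i$th row of $M$ followed by its $i$th column, with the diagonal entry replaced by zero. For $q=\operatorname{diag}(1,-1)$ and $i\ne j$, the number $\ip{R_i\xi,JR_j\xi}$ differs from $(MM^T-M^TM)_{ij}$ by at most $4$. Here $k=2$, $r(q)=1$ and $\rho=1/2$, so Theorem \ref{indefinite} gives the upper bound. Symmetric matrices give the lower bound.
\end{proof}

\begin{cor}
Let $A$ and $A'$ be the adjacency matrices of two independent copies of $G(n,p)$, where $p\le1/2$. Then
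\[
\pp\bigl(\hs{AA'-A'A}^2\le\eta_nn^3\bigr)=(1-p)^{(1/2+o(1))n^2}.
\]
\end{cor}
\begin{proof}
Let $R_i\xi$ consist of the $i$th rows of $A$ and $A'$, and let $q$ be the antisymmetric $2\times2$ matrix with $q_{12}=1$. Then $\ip{R_i\xi,JR_j\xi}=(AA'-A'A)_{ij}$ and $r(q)=1$, which gives the upper bound. The event $A'=0$ gives the lower bound.
\end{proof}

\subsection{Open questions}
We have made no attempt to quantify the terms $o(n^2)$, and the conjectured bound $2^{O(n\log n)}$ for Hadamard matrices remains far away. Can one at least save a power of $n$ in the exponent? Is there an analogue of Theorem \ref{regularity} for identities of higher degree? In particular, are there only $2^{o(n^2)}$ graphs with a bounded number of distinct eigenvalues? What does a typical normal sign matrix look like? Finally, what is the exponent in Corollary \ref{fourcycle} for every fixed $\eta\in(0,1)$? This last question belongs to the large deviation problem for the spectral measure of a Wigner matrix, which is surveyed in \cite{guionnet}.

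\begin{thebibliography}{99}

\bibitem{cd} S.~Chatterjee and A.~Dembo. Nonlinear large deviations. {\it Adv. Math.} {\bf 299} (2016).

\bibitem{cv} S.~Chatterjee and S.~R.~S.~Varadhan. The large deviation principle for the Erd\H{o}s-R\'enyi random graph. {\it European J. Combin.} {\bf 32} (2011).

\bibitem{ctv} K.~Costello, T.~Tao and V.~Vu. Random symmetric matrices are almost surely nonsingular. {\it Duke Math. J.} {\bf 135} (2006).

\bibitem{dv} A.~Deneanu and V.~Vu. Random matrices: probability of normality. {\it Adv. Math.} {\bf 346} (2019).

\bibitem{em} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. {\it IEEE Trans. Inform. Theory} {\bf 68} (2022).

\bibitem{eldan13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. {\it Geom. Funct. Anal.} {\bf 23} (2013).

\bibitem{eldan20} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. {\it Probab. Theory Related Fields} {\bf 176} (2020).

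\bibitem{fjz} A.~Ferber, V.~Jain and Y.~Zhao. On the number of Hadamard matrices via anti-concentration. {\it Combin. Probab. Comput.} {\bf 31} (2022).

\bibitem{guionnet} A.~Guionnet. Rare events in random matrix theory. {\it Proc. Int. Cong. Math. 2022}, Vol.~2, 1008--1052.

\bibitem{hms} M.~Harel, F.~Mousset and W.~Samotij. Upper tails via high moments and entropic stability. {\it Duke Math. J.} {\bf 171} (2022).

\bibitem{huangli} D.~Huang and S.~Li. The lower tail of triangle counts in sparse random graphs. arXiv:2610.32879 (2026).

\bibitem{likny} S.~Lim, S.~Im, T.~Kim, K.~Nam and H.~Yang. Bipodal optimizers in the upper-tail variational problem for regular subgraph densities. arXiv:2609.15222 (2026).

\bibitem{lovasz} L.~Lov\'asz. {\it Large networks and graph limits.} American Mathematical Society, 2012.

\bibitem{lz} E.~Lubetzky and Y.~Zhao. On replica symmetry of large deviations in random graphs. {\it Random Structures Algorithms} {\bf 47} (2015).

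\bibitem{montanari} A.~Montanari. Estimating random variables from random sparse observations. {\it European Trans. Telecommunications} {\bf 19} (2008).

\bibitem{odlyzko} A.~M.~Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. {\it J. Combin. Theory Ser. A} {\bf 47} (1988).

\bibitem{rt} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. {\it Proc. 23rd ACM-SIAM Symposium on Discrete Algorithms} (2012).

\bibitem{ry} A.~Rao and A.~Yehudayoff. Anticoncentration and the exact gap-Hamming problem. {\it SIAM J. Discrete Math.} {\bf 36} (2022).

\bibitem{ss} D.~A.~Spielman and N.~Srivastava. An elementary proof of the restricted invertibility theorem. {\it Israel J. Math.} {\bf 190} (2012).

\bibitem{talagrand} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. {\it Publ. Math. IH\'ES} {\bf 81} (1995).

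\bibitem{zhao} Y.~Zhao. On the lower tail variational problem for random graphs. {\it Combin. Probab. Comput.} {\bf 26} (2017).

\end{thebibliography}
\end{document}
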